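\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\newcommand{\db}{\bar\partial}

\begin{document}
\title{AMENABLE FUNDAMENTAL GROUPS OF PROJECTIVE MANIFOLDS WITH MANY ENTIRE CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}
Suppose $X$ is a connected complex projective manifold that contains a Zariski dense entire curve. We show that every amenable quotient of $\pi_1(X)$ is virtually abelian, with no assumption of linearity. We deduce that a projective manifold whose general points are joined by chains of entire curves has virtually abelian fundamental group, as conjectured by Campana.

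\chapter{Introduction}

An entire curve in a complex manifold $X$ is a holomorphic map $\C\to X$. Such curves restrict the topology of a projective manifold. By the theorem of Bloch and Ochiai, a Zariski dense entire curve forces the Albanese map to be surjective, so that $b_1(X)\le 2\dim X$ \cite{Och77,Kaw80,GG80}.

\medskip
Campana's conjectures predict much more \cite[\S\S 7, 9]{Cam04}. The group $\pi_1(X)$ should be virtually abelian if $X$ contains a Zariski dense entire curve, and also if $X$ is $\C$-connected. Here we call $X$ {\bf $\C$-connected} if it has a subset of full measure in which any two points are joined by a finite connected chain of entire curves.

\medskip
Yamanoi proved the first prediction for the images of linear representations \cite{Yam10}. Cadorel, Deng and Yamanoi showed that linear images are virtually nilpotent for a larger class of quasi-projective manifolds, which includes the $\C$-connected ones \cite{CDY}; see the survey \cite{Den26}. Solvable quotients can be reduced to linear ones by a theorem of Delzant \cite{Del10}.

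\medskip
A recent preprint of OpenAI proves that compact K\"ahler manifolds which are special in Campana's sense have virtually abelian fundamental group \cite{OAI26}. To apply it here one would need to know that the manifolds in question are special. For a Zariski dense entire curve, that statement contains the Green--Griffiths conjecture. We do not use this preprint.

\medskip
The following two theorems are proved in section \ref{main}.

\begin{theorem}\label{A}
Let $X$ be a connected projective manifold containing a Zariski dense entire curve. Then every amenable quotient of $\pi_1(X)$ is virtually abelian.
\end{theorem}

\begin{theorem}\label{B}
The fundamental group of a $\C$-connected projective manifold is virtually abelian.
\end{theorem}

Theorem \ref{B} settles the second prediction for projective manifolds. Theorem \ref{A} settles the first when $\pi_1(X)$ is amenable; we do not settle it for non-amenable groups. Theorem \ref{A} also gives the Green--Griffiths conjecture for manifolds with a generically large amenable fundamental group (Corollary \ref{GG}).

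\medskip
An amenable group may have no linear representation with infinite image, so we work with representations on Hilbert spaces. Producing harmonic maps to Hilbert spaces by rescaling goes back to Mok \cite{Mok95}, Korevaar--Schoen \cite{KS97} and Shalom \cite{Sha00}. For their use on K\"ahler manifolds see also \cite{DG05}. Here the rescaling has to detect the fibres of the Albanese map. It therefore produces maps that are equivariant only up to affine functions of the Albanese coordinates. We call them sheared maps, and we extend Bloch's argument to them.

\medskip
Chapter \ref{back} collects known results and fixes notation. Chapter \ref{tools} contains three independent tools. Chapter \ref{results} treats sheared maps and proves the theorems. Chapter \ref{future} lists what remains open.

\chapter{Background}\label{back}

Section \ref{alb} recalls what is known about the Albanese map in our setting. Section \ref{hilb} concerns bundles of Hilbert spaces, and section \ref{shaf} recalls the Shafarevich map. Manifolds are connected. A property holds at a {\it general} point if it holds outside a proper algebraic subset, and at a {\it very general} point if it holds outside countably many.

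\section{The Albanese map}\label{alb}

Let $\tX$ be the universal covering of $X$ and put $\Gamma=\pi_1(X)$. Let $\alpha:X\to A$ be the Albanese map, $q=\dim A$ and $N=\ker(\Gamma\to\pi_1(A))$.

\begin{theorem}\label{known}
Suppose the projective manifold $X$ contains a Zariski dense entire curve.
\begin{enumerate}
\item[(a)] {\rm\cite{Yam10}} Every homomorphism $\Gamma\to GL_m(\C)$ has virtually abelian image.
\item[(b)] {\rm\cite{CDY}} The map $\alpha$ is surjective, its general fibre $F$ is connected, and $\pi_1(F)\to\Gamma\to\pi_1(A)\to1$ is exact.
\end{enumerate}
\end{theorem}

In particular $N$ is finitely generated. The hypothesis passes to finite \'etale coverings, and their irregularities are at most $\dim X$. We say that $X$ satisfies $(*)$ if it contains a Zariski dense entire curve and no finite \'etale covering has larger irregularity.

\begin{lemma}\label{N}
If $X$ satisfies $(*)$, then every virtually solvable quotient of $N$ is finite.
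\end{lemma}

\begin{proof}
Otherwise some subgroup $N_1$ of finite index in $N$ has infinite abelianization. We may take $N_1$ characteristic. Let $K$ be the kernel of the map from $N_1$ onto its largest torsion-free abelian quotient. Then $\Gamma/K$ is virtually polycyclic, hence linear, and its Hirsch length exceeds $2q$. By Theorem \ref{known}(a) it is virtually abelian. So some finite covering has $b_1>2q$, contrary to $(*)$.
\end{proof}

\section{Flat Hilbert bundles}\label{hilb}

A unitary representation of $\Gamma$ defines a flat bundle of Hilbert spaces on $X$. In flat frames the elliptic estimates and the K\"ahler identities hold componentwise. Hence a closed form is the sum of a harmonic form and an $L^2$-limit of exact forms. Holomorphic forms are closed, holomorphic sections are parallel, and a harmonic one-form is the sum of a holomorphic and an antiholomorphic one.

A representation is {\it weakly mixing} if it has no non-zero finite-dimensional invariant subspace. This property passes to subgroups of finite index.

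\medskip
We use the following division principle. If all components of a holomorphic Hilbert-valued function are divisible by a scalar holomorphic function $\Delta\not\equiv0$, then the quotient is holomorphic. Indeed, the maximum principle on circles avoiding $\{\Delta=0\}$ shows that the quotient is locally bounded.

\medskip
Let $\mathcal L$ be a flat Hilbert bundle, not necessarily unitary, on a projective manifold. A {\it rational section} is a holomorphic section of $\mathcal L\otimes\mathcal O(D)$ for some divisor $D$. Rational sections are preserved by tensor operations and by differentiation along rational vector fields. By Cramer's rule, a linear dependence among them at the general point has rational coefficients. Thus kernels, images and intersections are again spanned by rational sections.

The components of a non-zero rational section $\sigma$ generate a coherent ideal. After blowing up, $\sigma$ spans a line subbundle of $\mathcal L$. If $\mathcal L$ is unitary, we call the resulting multivalued map $\Psi=[\sigma]$ a {\bf unitary map}. The form $\eta_\Psi=dd^c\log\|\sigma\|^2$ extends to a smooth semipositive form representing the Chern class of the dual line bundle. Its kernel is $\ker d\Psi$.

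We regard a rational section $\sigma$ as the unitary map $[1:\sigma]$. Rational subbundles and finite tuples of unitary maps become unitary maps through the Pl\"ucker and Segre embeddings. Fibres of unitary maps are always meant locally.

\section{The Shafarevich map}\label{shaf}

\begin{theorem}[\cite{Cam94,Kol95}]\label{sh}
Let $X$ be projective and $R$ a normal subgroup of $\pi_1(X)$. There are a Zariski open set $X^0\subset X$ and a smooth proper morphism $X^0\to B^0$ with connected fibres that has the following properties. The fundamental group of a fibre has finite image in $\pi_1(X)/R$. A subvariety through a very general point lies in a fibre whenever the fundamental group of its normalization has finite image in $\pi_1(X)/R$.
\end{theorem}

\chapter{Basic Tools}\label{tools}

In this chapter we prove an algebraicity criterion for leaves, a recurrence lemma for incomplete flows, and a growth bound for the fundamental group of a $\C$-connected manifold.

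\section{Algebraicity of leaves}

\begin{proposition}\label{leaves}
Let $Y$ be a projective manifold and $\K$ a Hilbert space. Let $h:\widetilde Y\to\K$ be holomorphic and equivariant for an affine isometric action $\rho$ of $\pi_1(Y)$. Assume that the linear part $\pi$ of $\rho$ is weakly mixing and has amenable image. Let $Y^0\subset Y$ be the set where $dh$ has its maximal rank $k$. Then almost every leaf of $\ker dh$ in $Y^0$ is Zariski open in a subvariety of $Y$.
\end{proposition}

\begin{proof}
We may assume that $k\ge1$ and that the differences $h(y)-h(y')$ span a dense subspace. By analyticity this remains true when $y,y'$ are confined to a small open set. Near a point over $Y^0$ the image of $h$ is a $k$-dimensional submanifold of $\K$, and it carries a real analytic K\"ahler metric.

Let $\mathfrak k$ be the real vector space of holomorphic maps $\xi:\widetilde Y\to\K$ that take values in the image of $dh$ over $Y^0$ and satisfy
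\begin{equation}\label{killing}
\langle \xi(x)-\xi(x'),h(y)-h(y')\rangle+\langle h(x)-h(x'),\xi(y)-\xi(y')\rangle=0
\end{equation}
for all $x,x',y,y'$. By (\ref{killing}), $\xi(x)$ depends only on $h(x)$, and $\xi$ induces Killing fields on the local images. So $\mathfrak k$ is finite-dimensional.

\medskip
{\it We claim that $\mathfrak k=0$.} The group $\pi_1(Y)$ acts on the complex span of $\mathfrak k$ by $\xi\mapsto\pi(\gamma)\,\xi\circ\gamma^{-1}$. This action factors through the amenable group $\rho(\pi_1(Y))$. If $\mathfrak k\ne0$, the Tits alternative \cite{Tit72} and the Lie--Kolchin theorem give a common eigenvector $\xi$ for a subgroup of finite index.

On the corresponding finite covering of $Y$, the current $d^c\log\|\xi\|^2$ is well defined. Thus $dd^c\log\|\xi\|^2$ is positive and exact on a compact K\"ahler manifold, so it vanishes. Hence the line $\C\xi(x)$ does not depend on $x$. This contradicts weak mixing.

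\medskip
{\it Next we claim that a leaf meets each small compact transversal $D$ in finitely many points.} Let $\Sigma$ be the image of a lift of a slightly larger transversal. Suppose one leaf meets $D$ in distinct points $p_1,p_2,\dots$. The germ of the image of $h$ is constant along a leaf in $\widetilde Y$. So there are $g_j\in\rho(\pi_1(Y))$ carrying the germ of $\Sigma$ at $h(p_1)$ to its germ at $h(p_j)$.

The $g_j$ commute with the exponential maps, so they map a fixed ball of $\Sigma$ into $\Sigma$. After passing to a subsequence, the maps $g_{j+1}g_j^{-1}$ are non-trivial holomorphic isometries of a fixed ball into $\Sigma$ that converge to the identity. An isometry depends smoothly on its $1$-jet. Divide $g_{j+1}g_j^{-1}-\mathrm{id}$ by the size of its $1$-jet and pass to a limit. We obtain a non-zero holomorphic Killing field. Composing it with $h$ gives a germ $\xi$ satisfying (\ref{killing}).

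By Nomizu's extension theorem for Killing fields \cite{Nom60}, applied to successive transversals, $\xi$ continues along every path over $Y^0$. Keep $x',y,y'$ in the original neighbourhood. Then (\ref{killing}) shows that the continuation is single-valued. It also shows that $\langle\xi,e\rangle$ extends holomorphically to $\widetilde Y$ for all $e$ in a dense subspace.

Near any point of $\widetilde Y$ choose $k$ such vectors $e_i$ and $k$ coordinate fields $\partial_j$ with $\Delta=\det\langle\partial_jh,e_i\rangle\not\equiv0$. Off $\{\Delta=0\}$ the vector $\xi$ is a combination of the $\partial_jh$. By Cramer's rule $\Delta\xi$ is holomorphic, and by the division principle so is $\xi$. Thus $0\neq\xi\in\mathfrak k$, a contradiction.

\medskip
It follows that the leaves are closed in $Y^0$. The form $\omega_h=dd^c\|h\|^2$ is smooth on $Y$, and $\omega_h^k$ is an invariant transverse measure. Let $L_p$ be the leaf through $p$, and let $\omega$ be a K\"ahler form. Fubini's theorem gives
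\[
\int_D\frac{\operatorname{vol}(L_p)}{\#(L_p\cap D)}\,\omega_h^k\;\le\; C\int_Y\omega_h^k\wedge\omega^{\dim Y-k}\;<\;\infty .
\]
So almost every leaf has finite volume. Its closure is analytic by Bishop's theorem \cite{Bis64}.
\end{proof}

\section{The recurrence lemma}

\begin{lemma}\label{rec}
Let $Z$ be a vector field with local flow $\phi_s$ on a manifold $\mathcal U$. Let $\nu$ be a finite measure with smooth positive density. Assume the following.
\begin{enumerate}
\item[(i)] There are compactly supported smooth functions $\chi_j$, eventually equal to $1$ on each compact set, with $\int|Z\chi_j|\,d\nu\to0$.
\item[(ii)] Along each orbit the Jacobian $J_s$ of $\phi_s$ is a polynomial in $s$. Moreover $J_s\ge(1+s)^{-C}$ for $s\ge0$, with $C$ independent of the orbit.
\end{enumerate}
Then almost every orbit is defined for all $s\geq0$ and is recurrent.
\end{lemma}

\begin{proof}
An orbit that ceases to exist before time $s_0$ leaves every compact set. If it starts in $\{\chi_j=1\}$, then the integral of $|Z\chi_j|$ along it is at least $1$. The starting points of such orbits therefore have measure at most $s_0(1+s_0)^C\int|Z\chi_j|\,d\nu$. This tends to $0$, so almost every orbit exists for all $s\ge0$.

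Since $\phi_s$ is injective, $\int J_s\,d\nu\le\nu(\mathcal U)$. By Fatou's lemma the polynomial $J_s$ is constant almost everywhere. Thus $\nu$ is preserved, and Poincar\'e's recurrence theorem applies.
\end{proof}

To check (i) we use a standard fact. The complement of a divisor in a projective manifold of dimension $d$ carries such cut-off functions with
\begin{equation}\label{cut}
\int d\chi_j\wedge d^c\chi_j\wedge\omega^{d-1}\longrightarrow0 .
\end{equation}

\section{Growth of the fundamental group}

The next argument is a Siegel lemma on the universal covering. For background on coverings without bounded plurisubharmonic functions see \cite{LZ98}.

\begin{proposition}\label{growth}
If $X$ is projective and $\C$-connected, then $\Gamma$ has subexponential growth. In particular $\Gamma$ is amenable.
\end{proposition}

\begin{proof}
Let $n=\dim X$ and $o\in\tX$. Take a sufficiently ample line bundle with positive curvature $\omega$. H\"ormander's estimate, with logarithmic poles along $\Gamma o$, gives a square integrable holomorphic section $s$ on $\tX$ with $|s(o)|=1$ that vanishes on the rest of $\Gamma o$. Such a section is bounded.

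Suppose the word balls $B_R$ grow exponentially. By counting coefficients, some combination $\sigma=\sum_{\gamma\in B_R}c_\gamma\,\gamma s$ with $\max|c_\gamma|=1$ vanishes at $o$ to order at least $c|B_R|^{1/n}$. Put
\[
u=\log|\sigma|-\log(|B_R|\sup|s|)-1 .
\]
Then $u\le-1$, $dd^cu\ge-\omega$, and $u(\gamma_0o)\ge-CR$ for some $\gamma_0\in B_R$.

Let $D$ be a small coordinate ball centred at $o$, and let $M(\gamma)$ be the mean of $-u$ over $\gamma D$. The submean inequality gives $M(\gamma_0)\le CR$. The Schwarz lemma gives $M(1)\ge e^{cR}$ for large $R$.

Follow $\max(M,R^2)$ along a word of length at most $R$ from $\gamma_0$ to $1$. We find $\gamma$ and a generator $t$ with
\[
M(\gamma t)\ge(1+\delta)\max(M(\gamma),R^2),
\]
where $\delta>0$ is independent of $R$. As $R\to\infty$, we may assume that $t$ is fixed and that $u\circ\gamma/M(\gamma t)$ converges in $L^1_{loc}$. The limit $v$ is plurisubharmonic and $v\le0$. Its means over $D$ and $tD$ differ, so it is not constant.

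On the other hand, $v$ is constant on every entire curve. Since $\Gamma$ is countable and $X$ is $\C$-connected, $v$ takes only countably many values on a set of full measure. As $v\in W^{1,1}_{loc}$, its gradient vanishes almost everywhere on each level set. So $v$ is constant, a contradiction.
\end{proof}

\chapter{Main Results}\label{results}

In section \ref{sheared} we show that sheared maps factor through the Albanese map. In section \ref{finite} we deduce that $N$ has finite image in every amenable quotient of $\Gamma$. Section \ref{main} completes the proofs. In the first two sections $X$ satisfies $(*)$.

\section{Triviality of sheared maps}\label{sheared}

Let $A'$ be the quotient of $A$ by an abelian subvariety. Let $V$ be the universal covering of $A'$ and $z:\tX\to V$ the induced map.

\begin{definition}
A holomorphic map $h$ from $\tX$ to a Hilbert space $\K$ is {\bf sheared over $A'$} if
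\[
h\circ\gamma=\pi(\gamma)h+c_\gamma\circ z\qquad(\gamma\in\Gamma).
\]
Here $\pi$ is a unitary representation with amenable image, and the $c_\gamma:V\to\K$ are complex affine maps.
\end{definition}

Then $H=(h,z)$ is equivariant for an affine action of $\Gamma$ on $\K\times V$. The linear part of this action is $\pi$ on $\K$ and is trivial on the quotient $V$.

\begin{proposition}\label{triv}
Every map sheared over $A$ is a holomorphic function of $z$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{A minimal counterexample}

By Theorem \ref{known}(b) the general fibre $\tX_a=z^{-1}(a)$ is connected. It is enough to show that $h$ is constant on it. The resulting function of $z$ is then locally bounded, since $\alpha$ is proper, and so it extends to all of $V$.

Project $h|_{\tX_a}$ to a finite-dimensional $N$-invariant subspace. The projection is equivariant for an affine action of $N$ with amenable linear image. By the Tits alternative and Lemma \ref{N} this action has finite image. The projection thus descends to a compact manifold and is constant. The closed span of all such subspaces is $\Gamma$-invariant. Passing to its orthogonal complement, we may assume that {\bf $\pi|_N$ is weakly mixing}.

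Suppose now that some map with this linear part is sheared over some $A'$ and is not constant on the Albanese fibres. Choose it with {\bf $\dim A'$ minimal}. From now on $z$, $V$ and $\tX_a$ refer to this $A'$. The general $\tX_a$ is still connected and $N$-invariant. Let $k\ge1$ be the generic rank of $h$ on it.

Apply Proposition \ref{leaves} to the general fibres of $X\to A'$. It shows that almost every leaf of $\ker dH$ is algebraic. The Chow variety has countably many components, so the general leaf is algebraic. After blowing up $X$, the leaves are the general fibres of a morphism $\varphi:X\to B$ with connected fibres. On a Zariski open set $B^0$, the map $H$ descends to a multivalued immersion whose branches differ by elements of $\Gamma$. We write $\Sigma\subset\K\times V$ for its local images, and $\Sigma_a$ for their slices over $a\in V$.

Let $M\subset X$ be a general complete intersection of dimension $\dim B$. Shrink $B^0$ so that its preimage $M^0\subset M$ is finite and \'etale over it. All rational sections below live on $M$, or on varieties mapping to $M$.

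\subsection{The Gauss map}

For $x\in M^0$ translate the germ of $\Sigma_a$ at $h(x)$ to the origin. Consider the partial derivatives at the origin, of orders $1$ to $m$, of $y\mapsto(y,y^{\otimes2},\dots,y^{\otimes m})$ along this germ. They span a finite-dimensional subspace which is equivalent to the $m$-jet of the germ. Derivatives of $h$ along the fibres of $z$ transform by $\pi$. So this subspace defines a unitary map $\G_m$ on $M$. Choose $\G=\G_m$ of maximal generic rank.

\begin{lemma}\label{gauss}
At a general point, $dz$ is injective on $\ker d\G$. No fixed vector $e\neq0$ of $V$ lies in $dz(\ker d\G)$ at the general point.
\end{lemma}

\begin{proof}
Move $x$ with velocity $v$. The translated germ then moves with a normal velocity field. Up to sign, its value at $y\in\Sigma_a$ is the class of the constant vector $dH(v)$ modulo $T_y\Sigma$. We have $d\G_m(v)=0$ exactly when this field vanishes to order $m$. Hence, at a very general point, $dH$ identifies $\ker d\G$ with
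\[
\mathcal T_a=\bigcap_{y\in\Sigma_a}T_y\Sigma .
\]
By analytic continuation along $\tX_a$, this finite-dimensional space is $N$-invariant. Weak mixing gives $\mathcal T_a\cap\K=0$, which is the first assertion. It also follows that $N$ fixes $\mathcal T_a$ pointwise.

Let $E_0$ be the space of all $e$ that lie in $dz(\ker d\G)$ at the general point. Work on a blow-up of $M$ where $\eta_\G$ is smooth. The push-forward of the class of $\eta_\G^{k+1}$ is a rational $(1,1)$-class on $A'$. The associated Hermitian form is semipositive. It vanishes on $e$ exactly when $\eta_\G$ is generically degenerate on $dz^{-1}(\C e)$, that is, when $e\in E_0$. So $E_0$ is the tangent space of an abelian subvariety $A''$.

For $e\in E_0$ there is an $N$-fixed vector $(\lambda(e),e)$. It is unique, because $N$ fixes no non-zero vector of $\K$. So $\lambda$ is linear, and since $N$ is normal these vectors are fixed by $\Gamma$. Extend $\lambda$ linearly to $V$. Then $h-\lambda\circ z$ is sheared over $A'/A''$. Minimality gives $E_0=0$.
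\end{proof}

The next lemma excludes two kinds of polynomial curves in $\Sigma$. Its proof is in the spirit of the study of flat leaves by Wu and Zheng \cite{WZ02}.

\begin{lemma}\label{poly}
\begin{enumerate}
\item[(a)] It is impossible that $\Sigma_a$ contains a germ of a line through the image of each general point of $M$.
\item[(b)] Let $S$ be a projective manifold with a surjective morphism to $M$. Let $\Psi$ be a unitary map on $S$ and $E\neq0$ a subspace of $V$. It is impossible that each general fibre of $\Psi$ is mapped by $z$ locally isomorphically to a translate of $E$, with $h$ a polynomial in $z$ on it.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we construct a flow satisfying Lemma \ref{rec}. Along its orbits $h$ is a polynomial in $s$, and $z$ moves with a fixed velocity $e$.

We first show that the velocity of such a flow lies in $\ker d\G$. Embed a general orbit in a holomorphic $k$-dimensional family of these polynomial curves, whose initial points fill an open subset of $\Sigma_a$. At time $s$ the family parametrizes $\Sigma_{a+se}$, except for finitely many $s$. The parametrization is polynomial in $s$. Hence $\G$ is a rational function of $s$ along the orbit, and its Fubini--Study speed tends to $0$ as $s\to\infty$. This speed is a continuous function on the phase space. By recurrence it vanishes almost everywhere, hence everywhere.

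It remains to construct the flows. The one for (a) has $e=0$ and the one for (b) has $e\ne0$. They contradict the first and the second assertion of Lemma \ref{gauss}, respectively.

\medskip
(a) Let $M_a$ be a component of a general fibre of $M\to A'$. Consider the tangent directions of $M_a\cap M^0$ whose lines have contact of order $m$ with $\Sigma_a$. They form a closed set. This set is also constructible, being the projection of the algebraic set of $m$-jets along which the derivatives of $h$ of orders $2$ to $m$ vanish. Hence the directions of lines contained in $\Sigma_a$ form an algebraic set.

Take a component dominating $M_a$, of dimension $d$. Let $\Lambda$ be a small enough Zariski open subset of it, and $\mathcal U\to\Lambda$ the circle bundle of unit vectors $v$. The map $(h,v)$ immerses $\mathcal U$ locally in $\K\times\K$. Let $\nu$ be the induced volume and put $\phi_s(h,v)=(h+sv,v)$.

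The metric on $\Lambda$ is $dd^c\|h\|^2+\eta_{[v]}$, up to normalization. It extends to a smooth semipositive form on a projective model. So $\nu$ is finite, and (i) follows from (\ref{cut}) and the Cauchy--Schwarz inequality.

The tangent space of $\mathcal U$ is the orthogonal sum of $\C(v,0)\oplus\mathbb R(0,iv)$ and a complex subspace $P\subset v^\perp\times v^\perp$ of dimension $d-1$. The differential of $\phi_s$ is $A_s(x,y)=(x+sy,y)$. It is unipotent on the first summand and preserves $v^\perp\times v^\perp$. Thus $J_s=\|(\wedge^{d-1}A_s)p\|^2$ for a unit vector $p\in\wedge^{d-1}P$. Since $\|A_s^{-1}\|\le1+s$, condition (ii) holds.

\medskip
(b) Fix $e\in E\setminus\{0\}$. On a small enough Zariski open subset of $S$, let $Z$ be the vector field tangent to the fibres of $\Psi$ with $dz(Z)=e$. Let $r$ be the generic rank of $\Psi$, put $d=\dim E$, and let $\omega'$ be a flat K\"ahler form on $A'$. The volume form $\nu=\eta_\Psi^r\wedge\omega'^{\,d}$ has finite mass and is preserved by $Z$. Moreover
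\[
|Z\chi|^2\,\nu\le C\,d\chi\wedge d^c\chi\wedge\eta_\Psi^r\wedge\omega'^{\,d-1},
\]
so (i) follows from (\ref{cut}).
\end{proof}

\subsection{Small maps}

Let $f$ be a Zariski dense entire curve in $X$, with lift $\tilde f$. Put $c=\varphi\circ f$ and $(g,\zeta)=H\circ\tilde f$. The curve $c$ lies in $B^0$ outside a discrete set. Let $\bar\omega$ be the trace on $B^0$ of a K\"ahler form of $M$, and set
\[
T(r)=\int_1^r\frac{ds}{s}\int_{|t|<s}c^*\bar\omega .
\]
If $V\ne0$, then $\zeta$ is not constant and $dd^c\|z\|^2\le C\bar\omega$. If $V=0$, the same holds for $g$ and $h$. In both cases $T(r)\ge c_0r^2$ for large $r$, with $c_0>0$.

For an entire map $F$ into a Hilbert space, let $\mu(F,r)$ be the mean of $\log(1+\|F\|^2)$ over $|t|=r$. Call $F$ {\bf small} if $\mu(F,r)=O(\log T(r))$ for $r$ outside a set of finite measure. Tensor polynomials in small maps are small.

Let $S_m$ be the Zariski closure of the curve $j_mc$ in the bundle $J_mB^0$ of $m$-jets of parametrized curves. It dominates $B$. By a unitary map on $S_m$ we mean a multivalued map with the following two properties. Its branches differ by the unitary action of $\Gamma$. Its pull-back to each component of the preimage of $S_m$ in $J_mM^0$ is a unitary map on a projective model. We call it small if, along $j_mc$, it is the projectivization of a small entire map.

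\begin{lemma}\label{small}
The map $(g,\zeta)$ and all its derivatives are small. The general fibres of a small unitary map on $S_m$ have positive dimension.
\end{lemma}

\begin{proof}
The form of the affine action shows that $\|H\|$ grows at most quadratically with the distance on the universal covering of $M$. The curve $c$ lifts to $M$ on a finite ramified covering of $\C$. So almost every radius of the disc $|t|<r$ lifts to $M$. By Cauchy--Schwarz, the mean length of these lifts is at most $C+C(rT'(r)\log r)^{1/2}$. Borel's lemma gives $T'\le T^2$ outside a set of finite measure. By concavity of the logarithm, $(g,\zeta)$ is small.

For any $F$, the density of $dd^c\log(1+\|F\|^2)$ dominates a constant multiple of $\|F'\|^2/(1+\|F\|^2)^2$. Jensen's formula and Borel's lemma, applied twice, give
\[
\mu(F',r)\le2\mu(F,r)+O(\log^+\mu(F,r)+\log r)
\]
outside a set of finite measure. So derivatives of small maps are small.

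Now let $\Psi$ be small and generically immersive. On a model of each component of the preimage of $S_m$, the semipositive form $\eta_\Psi$ represents a big line bundle. Kodaira's lemma gives a function $\psi\le0$, smooth off a divisor, such that $\eta_\Psi+dd^c\psi$ dominates a K\"ahler form there.

Average these functions over the sheets of $J_mM^0\to J_mB^0$. On a Zariski open subset of $S_m$ we obtain $\bar\psi\le0$ with
\[
\eta_\Psi+dd^c\bar\psi\ge\eps\,\bar\omega
\]
for some $\eps>0$. Let the small map $F$ represent $\Psi$ along the curve. The function $\log\|F\|^2+\bar\psi\circ j_mc$ is subharmonic off a closed countable set and is locally bounded above. So it extends to a subharmonic function on $\C$. Jensen's formula gives $\eps T(r)\le C\mu(F,r)+C$, which is absurd.
\end{proof}

\subsection{Bloch's argument}

\begin{proof}[Proof of Proposition \ref{triv}]
Through $H$ we identify a jet with a tuple $(g^{(j)},\zeta^{(j)})_{0\le j\le m}$. Let $V_0\subset V$ be the span of the values of $\zeta'$. Put $p=\dim V_0$ and take $m\ge p$. By Zariski density, at a general point of $S_m$ all $\zeta^{(j)}$ with $j\geq1$ lie in $V_0$, and $\zeta',\dots,\zeta^{(p)}$ form a basis of $V_0$.

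Define $\ell\in\operatorname{Hom}(V_0,\K)$ by $\ell(\zeta^{(j)})=g^{(j)}$ for $1\le j\le p$. Put $\Phi_j=g^{(j)}-\ell(\zeta^{(j)})$. The maps $c_\gamma$ cancel in this expression, so $\Phi_j$ transforms by $\pi$. Hence
\[
\Psi_0=(\zeta^{(j)},\Phi_j)_{1\le j\le m}
\]
is a unitary map. Clearing the Wronskian denominator shows that it is small.

The remaining coordinates $(\ell,g,\zeta)$ embed the fibres of $\Psi_0$ locally in $\mathcal A\times V$, where $\mathcal A=\operatorname{Hom}(V_0,\K)\times\K$. The group $\Gamma$ acts affinely on $\mathcal A\times V$. Its linear part is unitary on $\mathcal A$ and trivial on the quotient $V$.

\medskip
{\it Step 1. The fibres along the curve are affinely equivalent.} The dimension of the general fibre of $\Psi_0$ cannot increase with $m$. Fix $m$ for which it is least. Let $t_0$ be such that, for every $m'\ge m$, the jet $j_{m'}c(t_0)$ is a smooth point of $S_{m'}$ where $\Psi_0$ has maximal rank. This excludes only countably many points.

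Let $W_t\subset\mathcal A\times V$ be the fibre through $j_mc(t)$, with the curve point translated to the origin. To $w=(\lambda,v,e)\in W_{t_0}$ attach the curve
\[
t\longmapsto\bigl(g(t)+\lambda(\zeta(t)-\zeta(t_0))+v,\ \zeta(t)+e\bigr).
\]
It has the same values of $\Psi_0$ as $(g,\zeta)$, to all orders.

By the choice of $m$, for each $j$ its $(m+j)$-jet at $t_0$ lies in $S_{m+j}$ when $w$ is near $0$. Every element of $S_{m+j}$ defines a $j$-jet of a curve in $S_m$, because this is an algebraic condition satisfied along $c$. So the $m$-jet lift of our curve is tangent to $S_m$ to order $j$ at $t_0$.

This tangency is an analytic condition on $w$. It therefore holds on a connected neighbourhood of $0$ in $W_{t_0}$ that does not depend on $j$. Hence the lift lies in $S_m$. Comparing dimensions, we obtain for $t$ near $t_0$
\begin{equation}\label{transport}
W_t=L_t(W_{t_0}),\qquad L_t(\lambda,v,e)=\bigl(\lambda,\ v+\lambda(\zeta(t)-\zeta(t_0)),\ e\bigr).
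\end{equation}

\medskip
{\it Step 2. Refining the fibres.} Consider all small unitary maps on $S_m$ that refine $\Psi_0$ and whose fibres satisfy (\ref{transport}) for all but countably many $t_0$. Choose one, $\Psi$, with general fibres of least dimension. This dimension is positive by Lemma \ref{small}.

At a point of a general fibre $W$ put
\[
E=dz(TW)\subset V,\qquad F=TW\cap\mathcal A .
\]
Both are unitary maps. By (\ref{transport}), $E$ is constant along the curve. It is therefore constant on $S_m$, being a rational map to a Grassmannian of $V$.

Again by (\ref{transport}), the Pl\"ucker vector of $F$ along the curve is a polynomial in $\zeta(t)$. So $F$ is small. The fibres of $(\Psi,F)$ still satisfy (\ref{transport}). By minimality, $F$ is constant on the general fibre of $\Psi$.

\medskip
{\it Step 3. The contradiction.} Suppose $F\ne0$. Then $W$ is ruled by affine subspaces parallel to $F$. If $(\lambda,v)\ne0$, then $v+\lambda(\zeta(t)-\zeta(t_0))$ is not identically zero. So at a general point of $S_m$ the space $F$ has non-zero projection to $\K$. Thus $\Sigma_a$ contains a germ of a line through each general point. This contradicts Lemma \ref{poly}(a).

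Suppose $F=0$. Then $E\ne0$, and $W$ is the graph of a map from an open subset of a translate of $E$ to $\mathcal A$. The second derivative of this map lies in $\operatorname{Sym}^2E^*\otimes\mathcal A$. It transforms unitarily, because $\Gamma$ acts affinely. Along the curve it is transported by $L_t$, so it is small. As in Step 2 it is constant on $W$. Hence $h$ is a polynomial of degree at most two in $z$ on $W$. This contradicts Lemma \ref{poly}(b).
\end{proof}

\begin{corollary}\label{forms}
Let a unitary representation of $\Gamma$ have amenable image, and let $z_1,\dots,z_q$ be the Albanese coordinates. Then every harmonic one-form with values in it equals $\sum(b_k\,dz_k+c_k\,d\bar z_k)$, where the $b_k$ and $c_k$ are invariant vectors.
\end{corollary}

\begin{proof}
A primitive $h$ of a holomorphic one-form is sheared, so it is a function of $z$. Its partial derivatives $\partial h/\partial z_k$ are holomorphic sections of the flat bundle, hence parallel. For antiholomorphic forms use the conjugate representation.
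\end{proof}

\section{Reduction to the Albanese torus}\label{finite}

\begin{proposition}\label{fin}
The group $N$ has finite image in every amenable quotient $Q$ of $\Gamma$.
\end{proposition}

\begin{proof}
Replace $Q$ by the image of $\Gamma$ in $Q\times\pi_1(A)$. Let $Y\to X$ be the corresponding covering, so that $z:Y\to\C^q$ is defined. Suppose the image $N_Q$ of $N$ is infinite. Let $n=\dim X$ and fix a K\"ahler form $\omega$. Choose the coordinates so that
\[
\int_Xi\,dz_j\wedge d\bar z_k\wedge\omega^{n-1}=\delta_{jk}.
\]

{\it Step 1. Almost harmonic forms.} For $0<\eps<1$ consider $\Box=\db^*\db$ on $L^2(Y,e^{-\eps|z|^2})$. A function in its kernel is holomorphic and square integrable on almost every fibre of $z$. These fibres are connected infinite coverings of compact K\"ahler manifolds. So the kernel is zero by Yau's Liouville theorem \cite{Yau76}.

On $Y/N_Q$ the constant function $1$ is square integrable for this weight. So there are compactly supported functions there with arbitrarily small Rayleigh quotient. Since $N_Q$ is amenable, F\o lner sets lift them to such functions on $Y$, as in \cite{Bro81}. Hence $0$ lies in the spectrum of $\Box$.

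Choose $f\ne0$ with spectral support in $(0,\eps^2]$, and put $u=\db f/\|\db f\|$.

We regard weighted functions on $Y$ as sections of a Hilbert bundle $\mathcal E_\eps$ on $X$. Its unitary connection has the scalar curvature form
\[
\nabla^2=\eps\sum dz_k\wedge d\bar z_k .
\]
Over a fixed finite cover of $X$ by balls it has unitary frames in which the connection forms are scalar and $O(\eps)$. The transition functions are constant unitary operators multiplied by scalar functions $1+O(\eps)$. So elliptic estimates are uniform in $\eps$, and
\begin{equation}\label{u}
\|u\|=1,\qquad \db u=0,\qquad \|\db^*u\|_{H^s}\le C_s\eps\quad\text{for all }s .
\end{equation}

{\it Step 2. Rescaling.} Choose sections $w_1,\dots,w_q$ minimizing $\|r\|^2+\sum\|\nabla w_i\|^2$, where
\[
r=u-\sum w_i\,d\bar z_i .
\]
The forms $dz_i$ are independent on an open set. So the Kato and Poincar\'e inequalities give $\|w\|\le C(\|\sum w_id\bar z_i\|+\|\nabla w\|)$. Thus the minimizer exists and is bounded in $L^2$. It satisfies the pointwise equation
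\begin{equation}\label{EL}
\nabla^*\nabla w_i=\langle r,d\bar z_i\rangle .
\end{equation}
Put $\rho^2=\|r\|^2+\sum\|\nabla w_i\|^2+\eps$.

The form $(\db+\db^*)r$ differs from $\db^*u$ by a term of order zero in $\nabla w$. Combine this with (\ref{u}), (\ref{EL}) and the curvature formula. By induction on $s$, the forms $r/\rho$ and $\nabla w_i/\rho$ are bounded in every $H^s$.

Take an ultralimit as $\eps\to0$. The bundles $\mathcal E_\eps$ give a flat unitary bundle. Its holonomy factors through $Q$, since a loop that closes in $Y$ has scalar holonomy $1+O(\eps)$. By equicontinuity, derivatives and integrals pass to the limit.

Write $x$, $\beta_i$ and $\kappa$ for the limits of $r/\rho$, $\nabla w_i/\rho$ and $\eps/\rho^2$. Then $d\beta_i=0$ and
\begin{equation}\label{norm}
\|x\|^2+\sum\|\beta_i\|^2+\kappa=1 .
\end{equation}
If $\kappa>0$, then $\rho\to0$. In that case the $w_i$ converge to invariant vectors, not all zero, which we again denote by $w_i$.

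The limit of $\nabla u/\rho$ is the closed form
\[
\Theta=dx+\sum\beta_i\wedge d\bar z_i .
\]
By (\ref{u}) and the K\"ahler identities, $\Theta$ has type $(1,1)$ and $\Theta\wedge\omega^{n-1}=0$. In particular $\Theta$ is harmonic.

\medskip
{\it Step 3. The harmonic parts vanish.} This step is a limiting form of H\"ormander's identity. By Corollary \ref{forms} the harmonic part of $\beta_i$ is $\sum_k(b_{ik}dz_k+c_{ik}d\bar z_k)$, with invariant coefficients. Since $\alpha$ is surjective, $H^2(A,\C)$ injects into $H^2(X,\C)$. Because $\Theta$ has type $(1,1)$, we get $c_{ik}=c_{ki}$. Because $\Theta\wedge\omega^{n-1}=0$, we get $\sum b_{ii}=0$.

For a closed $(n-1,n-1)$-form $\Xi$ on $X$, Stokes' theorem gives
\[
\int\langle\nabla w_i\wedge\nabla w_j\rangle\wedge\Xi=\eps\int\langle w_i,w_j\rangle\sum_kdz_k\wedge d\bar z_k\wedge\Xi .
\]
Divide by $\rho^2$ and pass to the limit. Only the harmonic parts of the $\beta_i$ contribute to the left side. Hence
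\begin{equation}\label{comm}
\langle b_{ik},b_{jl}\rangle-\langle c_{il},c_{jk}\rangle=\kappa\,\delta_{kl}\langle w_i,w_j\rangle ,
\end{equation}
where the right side is read as $0$ if $\kappa=0$. Put $k=i$ and $l=j$, and sum over $i$ and $j$. We obtain
\[
-\sum\|c_{ij}\|^2=\kappa\sum\|w_i\|^2 .
\]
So $c=0$ and $\kappa=0$, and then (\ref{comm}) gives $b=0$. Thus each $\beta_i$ is a limit of exact forms. The same is then true of the harmonic form $\Theta$, so $\Theta=0$.

\medskip
{\it Step 4. A sheared map.} Write $\beta_i=dP_i$ on $\tX$. The $(0,1)$-form $x+\sum P_i\,d\bar z_i$ is closed, because $\Theta=0$. Each $P_i$ is equivariant up to additive constants. So the conjugate of a primitive of this form is sheared over $A$.

By Proposition \ref{triv} the form equals $\sum G_i\,d\bar z_i$, with $G_i$ antiholomorphic. Put $v_i=G_i-P_i$. Then $x=\sum v_i\,d\bar z_i$, so the $v_i$ are sections of the flat bundle.

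The form $dG_i=\beta_i+dv_i$ is antiholomorphic, hence harmonic. It is also a limit of exact forms, so it vanishes. Thus $\beta_i=-dv_i$. Now pair the limit of (\ref{EL}) with $v_i$ and sum over $i$. This gives $-\sum\|\beta_i\|^2=\|x\|^2$. So $x$ and all $\beta_i$ vanish, contradicting (\ref{norm}).
\end{proof}

\section{Main theorems}\label{main}

\begin{proof}[Proof of Theorem \ref{A}]
Pass to a finite \'etale covering that satisfies $(*)$. This replaces the given amenable quotient by a subgroup $Q$ of finite index. By Proposition \ref{fin}, $Q$ is an extension of a finitely generated abelian group by a finite group. So it is virtually abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{growth}, $\Gamma$ is amenable. Let $Z$ be the Zariski closure of an entire curve. By Theorem \ref{A}, the fundamental group of a resolution of $Z$ has virtually abelian image in $\Gamma$.

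We first show that $\Gamma$ is virtually polycyclic, using the normality argument of Campana and Koll\'ar \cite{Cam94,Kol95}. Among the normal virtually polycyclic subgroups $R$ of $\Gamma$, choose one for which the base $B^0$ in Theorem \ref{sh} has least dimension. Enlarge $R$ by the image of the fundamental group of a fibre. This is a finite extension, and it does not change the fibration. Now $\Gamma/R$ is a quotient of $\pi_1(B^0)$.

Suppose $\dim B^0>0$. Almost every fibre is joined by a chain to points outside it. So it meets an entire curve that it does not contain. The closure of this curve maps onto a subvariety $W\subset B^0$ of positive dimension. A dominant morphism induces a map with image of finite index on the fundamental groups of smooth Zariski open subsets. Hence $\pi_1(W_{reg})$ has virtually abelian image in $\Gamma/R$.

The subvarieties of $B^0$ fall into countably many irreducible families that are topologically locally trivial. So one such family dominates $B^0$ and has members with this property. Let $\Lambda\subset\Gamma/R$ be the image of $\pi_1(W_{reg})$ for a member $W$. It is normalized by the image of the fundamental group of the total space of the family, and that image has finite index.

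Take a normal subgroup $Q_1$ of finite index in $\Gamma/R$ that normalizes $\Lambda$. The group $\Lambda\cap Q_1$ has finitely many conjugates, each normal in $Q_1$. Their product is therefore a normal virtually polycyclic subgroup $R'/R$.

The preimages in $X$ of the members $W$ pass through very general points and have finite image in $\Gamma/R'$. They strictly contain the old fibres. So the base for $R'$ has smaller dimension, a contradiction. Thus $B^0$ is a point, and $\Gamma$ is virtually polycyclic.

\medskip
Since $\Gamma$ has subexponential growth, it is virtually nilpotent \cite{Wol68}. Pass to a finite covering on which it is torsion-free and nilpotent. On this covering almost every point lies in one of finitely many classes of points joined by chains.

The Albanese map of the covering is surjective. Otherwise its image would map onto a positive-dimensional subvariety of general type of an abelian variety. By \cite{Kaw80} (see also \cite{NW14}), all non-constant entire curves of that subvariety lie in a proper algebraic subset. This is incompatible with the existence of a class of positive measure.

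Hence the cup product $\wedge^2H^1(X,\mathbb Q)\to H^2(X,\mathbb Q)$ is injective. Its kernel is dual to $([\Gamma,\Gamma]/[\Gamma,[\Gamma,\Gamma]])\otimes\mathbb Q$. A torsion-free nilpotent group for which this space vanishes is abelian.
\end{proof}

A quotient of $\pi_1(X)$ is {\it generically large} if the corresponding map in Theorem \ref{sh} is birational.

\begin{corollary}\label{GG}
Let $X$ be a projective manifold whose fundamental group has a generically large amenable quotient. If $X$ contains a Zariski dense entire curve, then a finite \'etale covering of $X$ is birational to an abelian variety. In particular, if $X$ is of general type, then every entire curve in $X$ is algebraically degenerate.
\end{corollary}

\begin{proof}
On a covering satisfying $(*)$, the general Albanese fibre has finite image in the quotient, by Proposition \ref{fin}. So it is a point. By Theorem \ref{known}(b) the Albanese map is birational.
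\end{proof}

\begin{remark}
Both theorems fail for compact complex manifolds that are not K\"ahler. An Inoue surface $S_M$ contains entire curves but no compact curves. Its fundamental group is solvable of exponential growth. The Iwasawa manifold is $\C$-connected, and its fundamental group is nilpotent but not virtually abelian.
\end{remark}

\begin{remark}
Compactness is also needed. There are quasi-projective manifolds with a Zariski dense entire curve whose fundamental group is nilpotent but not virtually abelian \cite{CDY}.
\end{remark}

\chapter{Future Work}\label{future}

\section{Non-amenable groups}

By Theorem \ref{A}, the conjecture for Zariski dense entire curves is now equivalent to the amenability of $\pi_1(X)$. The proof of Proposition \ref{growth} gives a non-constant bounded above plurisubharmonic function on $\tX$ whenever the group has exponential growth. This function is constant on each lift of the curve. A single Zariski dense curve may lie in a pluripolar set, however, so this does not give a contradiction.

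\section{The K\"ahler setting}

Projectivity enters through Theorem \ref{known}, the multisection $M$, Kodaira's lemma and the ample bundle in Proposition \ref{growth}. We expect both theorems to hold for compact K\"ahler manifolds, but we have not proved this.

\begin{thebibliography}{OAI26}
\bibitem[Bis64]{Bis64} E. Bishop, Conditions for the analyticity of certain sets, Michigan Math. J. 11 (1964).
\bibitem[Bro81]{Bro81} R. Brooks, The fundamental group and the spectrum of the Laplacian, Comment. Math. Helv. 56 (1981).
\bibitem[CDY]{CDY} B. Cadorel, Y. Deng and K. Yamanoi, Hyperbolicity and fundamental groups of complex quasi-projective varieties, arXiv:2212.12225.
\bibitem[Cam94]{Cam94} F. Campana, Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes, Bull. Soc. Math. France 122 (1994).
\bibitem[Cam04]{Cam04} F. Campana, Orbifolds, special varieties and classification theory, Ann. Inst. Fourier 54 (2004).
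\bibitem[Del10]{Del10} T. Delzant, L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes, Math. Ann. 348 (2010).
\bibitem[DG05]{DG05} T. Delzant and M. Gromov, Cuts in K\"ahler groups, Progr. Math. 248, Birkh\"auser, 2005.
\bibitem[Den26]{Den26} Y. Deng, Topology, hyperbolicity, and the Shafarevich conjecture for complex algebraic varieties, arXiv:2512.24458.
\bibitem[GG80]{GG80} M. Green and P. Griffiths, Two applications of algebraic geometry to entire holomorphic mappings, The Chern Symposium 1979, Springer, 1980.
\bibitem[Kaw80]{Kaw80} Y. Kawamata, On Bloch's conjecture, Invent. Math. 57 (1980).
\bibitem[Kol95]{Kol95} J. Koll\'ar, Shafarevich Maps and Automorphic Forms, Princeton University Press, 1995.
\bibitem[KS97]{KS97} N. Korevaar and R. Schoen, Global existence theorems for harmonic maps to non-locally compact spaces, Comm. Anal. Geom. 5 (1997).
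\bibitem[LZ98]{LZ98} V. Lin and M. Zaidenberg, Liouville and Carath\'eodory coverings in Riemannian and complex geometry, arXiv:alg-geom/9611020.
\bibitem[Mok95]{Mok95} N. Mok, Harmonic forms with values in locally constant Hilbert bundles, J. Fourier Anal. Appl., Kahane special issue (1995).
\bibitem[NW14]{NW14} J. Noguchi and J. Winkelmann, Nevanlinna Theory in Several Complex Variables and Diophantine Approximation, Springer, 2014.
\bibitem[Nom60]{Nom60} K. Nomizu, On local and global existence of Killing vector fields, Ann. of Math. 72 (1960).
\bibitem[Och77]{Och77} T. Ochiai, On holomorphic curves in algebraic varieties with ample irregularity, Invent. Math. 43 (1977).
\bibitem[OAI26]{OAI26} OpenAI, The abelianity conjecture for special compact K\"ahler manifolds, preprint, September 2026, github.com/openai/math.
\bibitem[Sha00]{Sha00} Y. Shalom, Rigidity of commensurators and irreducible lattices, Invent. Math. 141 (2000).
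\bibitem[Tit72]{Tit72} J. Tits, Free subgroups in linear groups, J. Algebra 20 (1972).
\bibitem[Wol68]{Wol68} J. A. Wolf, Growth of finitely generated solvable groups and curvature of Riemannian manifolds, J. Differential Geom. 2 (1968).
\bibitem[WZ02]{WZ02} H. Wu and F. Zheng, Compact K\"ahler manifolds with nonpositive bisectional curvature, J. Differential Geom. 61 (2002).
\bibitem[Yam10]{Yam10} K. Yamanoi, On fundamental groups of algebraic varieties and value distribution theory, Ann. Inst. Fourier 60 (2010).
\bibitem[Yau76]{Yau76} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, Indiana Univ. Math. J. 25 (1976).
\end{thebibliography}

\end{document}
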